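\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddiv}{\mathrm{div}_v}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Kinetic boundary Harnack estimates in rough domains]{Boundary Harnack estimates for kinetic Fokker--Planck equations with rough coefficients in rough domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

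\keywords{kinetic, Fokker--Planck, Kolmogorov, boundary Harnack, Lipschitz domain, measurable coefficients}
\subjclass[2020]{35Q84, 35B65, 35K70}

\begin{abstract}
We prove boundary Harnack estimates for kinetic Fokker--Planck equations with bounded measurable coefficients. In spatial Lipschitz domains with absorbing walls, the quotient of two positive solutions is H\"older continuous up to the boundary outside the incoming layer, for all ellipticity and Lipschitz constants. More generally, two nonnegative solutions are asymptotically proportional at every point where one of them vanishes to finite order. In intrinsic Lipschitz domains $\{v_n>\psi(t,x,v')\}$, whose boundary depends on all variables, we prove H\"older continuity up to the whole boundary under a one-sided condition on the dependence of $\psi$ on $x_n$. Without such a condition the result is false, even for the Kolmogorov equation in the algebraic domain $\{12x_n+v_n^3>0\}$.
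\end{abstract}

\maketitle

\section{Introduction}

This article is devoted to boundary Harnack estimates for the kinetic Fokker--Planck equation
\begin{equation}\label{eq:PDE}
\partial_tf+v\cdot\nabla_xf-\ddiv(A\nabla_vf)=B\cdot\nabla_vf
\end{equation}
in an open set $D\subset\R^{1+2n}$ of points $z=(t,x,v)$ whose boundary absorbs particles. The symmetric matrix $A$ and the vector $B$ are only assumed to be measurable functions of $z$ with
\begin{equation}\label{eq:ell}
\Lambda^{-1}I\le A\le\Lambda I,\qquad |B|\le\Lambda .
\end{equation}
With such coefficients, \eqref{eq:PDE} is the linear model behind the regularity theory of the Landau equation \cite{GIMV19}. The physical case is $D=\R\times\Omega\times\R^n$. There, absorption means that $f=0$ on the incoming boundary $\gamma_-=\{x\in\partial\Omega,\ v\cdot n_x<0\}$, where $n_x$ is the outer normal.

Even for smooth data, solutions are in general no better than $C^{1/2}$ at the grazing set $\gamma_0=\{x\in\partial\Omega,\ v\cdot n_x=0\}$ \cite{KW26a}. Kim and Weidner \cite{KW26b} showed that this singularity cancels in the quotient of two solutions, outside a layer around $\gamma_-$. Their proof compares both solutions with an explicit one-dimensional profile. It requires H\"older continuous coefficients and a $C^{2,\eps}$ boundary.

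For elliptic and parabolic equations, the strength of the boundary Harnack principle is that it needs no profile. It holds for measurable coefficients in Lipschitz domains \cite{CFMS81,FSY99}, where the rate at which solutions vanish is unknown and varies from point to point. Following a question of Nystr\"om and Polidoro \cite{NP16}, Kim and Weidner propose in \cite[Remark 1.4]{KW26b} to study the corresponding kinetic problem:
\begin{center}
\emph{Do boundary Harnack estimates hold in spatial Lipschitz domains,\\ and in domains whose boundary depends jointly on $(t,x,v)$?}
\end{center}
We treat both parts of this question, for measurable coefficients. The answer to the first part is positive. The answer to the second depends on an orientation of the boundary, and it is negative in general.

\subsection{Main results}

We write $x=(x',x_n)$, $v=(v',v_n)$ and $Q_r=(-r^2,0]\times B_{r^3}\times B_r$. By an \emph{absorbed solution} we mean a bounded nonnegative weak solution of \eqref{eq:PDE} that satisfies the absorbing boundary condition. This notion, the cylinders $Q_r(z_0)$ and the kinetic H\"older norms are defined in Section~\ref{sec:prelim}.

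We say that $D$ is \emph{of class \textup{(S)}} if
\begin{equation}\label{eq:S}
D=\{d>0\},\qquad d(t,x):=x_n-\psi(t,x'),\qquad \psi\text{ locally Lipschitz},\quad|\nabla_{x'}\psi|\le L .
\end{equation}
Thus the wall is a Lipschitz graph which may move. None of our constants depends on $\partial_t\psi$.

The incoming layer is defined in \cite{KW26b} through the normal vector, which is not suitable for a Lipschitz wall. We use free trajectories instead. For $M\ge1$ let
\begin{equation}\label{eq:NM}
\cN_M:=\big\{(t,x,v)\in D:\ d(t-s,x-sv)\ge-Ms^{3/2}\ \text{ for all }s\in[0,1]\big\}.
\end{equation}
In the half-space, $\cN_M\cap Q_1$ is the part of $D\cap Q_1$ where $27M^2x_n\ge4v_n^3$. If $\psi=\psi(x')\in C^{1,1/2}$ and $M=1+[\nabla\psi]_{C^{1/2}}$, then $\cN_M$ contains all points of $D\cap Q_1$ with $d\ge(v\cdot\nabla_x d)^3$. So $\cN_M$ extends to Lipschitz walls the region $\mathcal R_0\cup\mathcal R_+$ on which the estimates of \cite{KW26b} hold.

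\begin{theorem}\label{thm:spatial}
Let $D$ be of class \textup{(S)} and let $M\ge1$. There are $\rho=\rho(L,M)\in(0,1)$ and $\alpha=\alpha(n,\Lambda,L,M)\in(0,1)$ with the following property. Let $f_1,f_2\le1$ be absorbed solutions in $D\cap Q_1$. Assume that $z_*=(-\rho^2,\rho^{5/2}e_n,0)\in D$ and $f_2(z_*)\ge c_0>0$. Then $f_2>0$ in $\cN_M\cap Q_{\rho/2}$ and
\[
\Big\|\frac{f_1}{f_2}\Big\|_{C^\alpha(\cN_M\cap Q_{\rho/2})}\le C,\qquad C=C(n,\Lambda,L,M,c_0).
\]
\end{theorem}

Class (S) is invariant under Galilean changes of frame. Hence the theorem applies to a fixed Lipschitz domain near any boundary point $(t_0,x_0,v_0)$, with $\alpha$ independent of $v_0$.

Solutions vanish to infinite order at a smooth incoming boundary \cite{Sil22}, and their quotient can be unbounded there \cite[Example 5.14]{KW26b}. Our second result shows that at a Lipschitz wall, decay faster than every power is the only obstruction to a common boundary behavior. It requires no geometric assumption at the point under consideration.

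\begin{theorem}\label{thm:expansion}
Let $D$ be of class \textup{(S)}, let $f_1,f_2\le1$ be absorbed solutions in $D\cap Q_1$, and let $z_0\in\overline D\cap Q_{1/2}$. Assume that, for some $\beta,c_0>0$,
\begin{equation}\label{eq:finite}
\sup_{D\cap Q_r(z_0)}f_2\ge c_0r^\beta\qquad\text{for all }r\in(0,\tfrac12].
\end{equation}
Then there is $\kappa\in[0,C]$ such that, for all $r\in(0,\frac12]$,
\begin{equation}\label{eq:expansion}
|f_1-\kappa f_2|\le C\big(r^\alpha f_2+r^{\beta+1}\big)\qquad\text{in }D\cap Q_r(z_0).
\end{equation}
Here $\alpha\in(0,1)$ depends only on $n,\Lambda,L,\beta$, and $C$ depends in addition on $c_0$. In particular,
\[
\sup_{D\cap Q_r(z_0)}|f_1-\kappa f_2|\le Cr^\alpha\sup_{D\cap Q_r(z_0)}f_2 .
\]
\end{theorem}

At large scales, the same method gives a Liouville theorem.

\begin{corollary}\label{cor:Liouville}
Let $D$ be of class \textup{(S)} and let $B=0$. Let $f_1,f_2$ be absorbed solutions in $D\cap Q_R$ for every $R>0$, with at most polynomial growth. Then $f_1$ and $f_2$ are linearly dependent.
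\end{corollary}

We turn to boundaries that depend on all variables. As in \cite{NP16,Nys26}, a set
\begin{equation}\label{eq:V}
D=\{v_n>\psi(t,x,v')\}
\end{equation}
is an \emph{intrinsic Lipschitz domain} if any two points $(t,x,v)$ and $(s,y,w)$ on the graph of $\psi$ satisfy
\begin{equation}\label{eq:Lip}
|v_n-w_n|\le L\big(|t-s|^{1/2}+|x-y-(t-s)w|^{1/3}+|v'-w'|\big).
\end{equation}
We say that $D$ is \emph{of class \textup{(V$_\delta$)}} if, in addition,
\begin{equation}\label{eq:onesided}
\psi(t,x-\Delta e_n,v')\le\psi(t,x,v')+\delta\Delta^{1/3}\qquad\text{for all }(t,x,v')\text{ and }0<\Delta\le1 .
\end{equation}
This restricts only the rate at which $\psi$ may decrease in $x_n$. It holds with $\delta=0$ whenever $\psi$ is nondecreasing in $x_n$.

\begin{theorem}\label{thm:joint}
There are $\delta,\alpha\in(0,1)$ depending only on $n,\Lambda,L$, and $\rho\in(0,1)$ and $z_*\in Q_{1/4}$ depending only on $n,L$, with the following property. Let $D$ be of class \textup{(V$_\delta$)} with $0\in\partial D$. Then $z_*\in D$. If $f_1,f_2\le1$ are absorbed solutions in $D\cap Q_1$ with $f_2(z_*)\ge c_0>0$, then $f_2>0$ in $D\cap Q_\rho$ and
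\[
\Big\|\frac{f_1}{f_2}\Big\|_{C^\alpha(D\cap Q_\rho)}\le C,\qquad C=C(n,\Lambda,L,c_0).
\]
\end{theorem}

One might expect \eqref{eq:onesided} to be a technical assumption, but it cannot be removed.

\begin{theorem}\label{thm:counter}
The set $D=\{12x_n+v_n^3>0\}$ is an intrinsic Lipschitz domain. There are bounded, smooth and strictly positive solutions $f_1,f_2$ of $\partial_tf+v\cdot\nabla_xf=\Delta_vf$ in $D\cap Q_1$, vanishing continuously on $\partial D$, such that
\[
\frac{f_1}{f_2}=1\quad\text{where }x_n\le0,\qquad\frac{f_1}{f_2}=2\quad\text{where }v_n=0 .
\]
In particular, $f_1/f_2$ has no limit at the origin.
\end{theorem}

\begin{remark}\label{rem:main}
\begin{itemize}
\item[(i)] Consider the domains $\{v_n>c\,x_n^{1/3}\}$ with $c\in\R$. Quotients are H\"older continuous for all uniformly elliptic coefficients if and only if $c\ge0$ (see Subsection~\ref{subsec:sharp}). In this sense the sign in \eqref{eq:onesided} is sharp.
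\item[(ii)] Our results concern nonnegative solutions without source terms. Theorem~\ref{thm:spatial} makes no claim about the quotient outside $\cN_M$.
\item[(iii)] For measurable coefficients, solutions are only H\"older continuous in the interior. The higher order estimates of \cite{KW26b} therefore have no counterpart in our setting.
\end{itemize}
\end{remark}

\subsection{Discussion of the literature}

The boundary Harnack principle for harmonic functions in Lipschitz domains goes back to \cite{Dah77,Anc78}. It was extended to measurable coefficients in \cite{CFMS81}. For parabolic equations, the H\"older continuity of quotients is usually derived from a Carleson estimate and a backward Harnack inequality, see \cite{FSY99}. The interior Harnack inequality for \eqref{eq:PDE} is due to Golse, Imbert, Mouhot and Vasseur \cite{GIMV19}, see also \cite{GM22}.

At spatial boundaries, H\"older estimates for a single solution with measurable coefficients were proved in \cite{Sil22,Zhu24}. The finer results in \cite{HLW24,KW26a,KW26b} concern constant or H\"older continuous coefficients and rest on the explicit half-space solution (see \cite{GJW99}). The closest one to Theorems~\ref{thm:spatial} and \ref{thm:expansion} is \cite[Theorem 1.1]{KW26b}. For constant coefficients in the half-space, \cite{KW26a} also contains a Liouville theorem, which allows solutions to change sign.

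In domains of the form \eqref{eq:V}, Nystr\"om and Polidoro \cite{NP16} proved the H\"older continuity of quotients when $\psi$ does not depend on $x_n$. Litsg{\aa}rd and Nystr\"om \cite{LN22} treated rough coefficients under the same symmetry. Their Carleson estimate and a weak comparison principle hold without it, but their H\"older estimate uses it. Recently, Nystr\"om \cite{Nys26} allowed $\psi$ to depend on $x_n$, for constant coefficients and provided that the $C^{1/3}$ seminorm of $\psi$ in $x_n$ is small. This has applications to the obstacle problem \cite{Nys26b}. His proof uses the invariance of the limiting problem under translations in $x_n$.

Theorem~\ref{thm:joint} needs no such invariance, neither of the domain nor of the coefficients, and it requires smallness on one side only. Theorem~\ref{thm:counter} shows that the H\"older estimates of \cite{NP16,LN22,Nys26} do not extend to all intrinsic Lipschitz domains.

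\subsection{Strategy of the proof}

The classical proofs show that the oscillation of $f_1/f_2$ decays from one scale to the next. At a Lipschitz wall this meets two difficulties. The oscillation may be infinite, because of the incoming layer. Moreover, a particle with velocity of order one sees the wall move by $r^2$ in time $r^2$, whereas the cylinder $Q_r$ has width $r^3$. So the rescaled walls are not equicontinuous in time, and there need not be any interior reference points.

We replace the oscillation by a weighted quantity, which discounts the points where the solutions are small. All our positive results follow from the next estimate.

\begin{theorem}\label{thm:key}
For every $N\ge1$ there are $\delta=\delta(n,\Lambda,N)>0$, and $p\ge3$ and $C$ depending only on $n,\Lambda,L,N$, with the following property. Let $D$ be of class \textup{(S)} or \textup{(V$_\delta$)} with $0\in\overline D$. Let $f_1,f_2$ be absorbed solutions in $D\cap Q_1$, and set $f=f_1+f_2$ and $u=f_1/f$. Then, for all $r\in(0,1]$ and $z,w\in D\cap Q_r$,
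\begin{equation}\label{eq:key}
|u(z)-u(w)|^p\,f(z)f(w)\le Cr^N\|f\|_{L^\infty(D\cap Q_1)}^2 .
\end{equation}
The left-hand side is read as zero if $f(z)f(w)=0$.
\end{theorem}

The important feature is that $N$ is arbitrary. Once $N$ is large compared with the order of vanishing of $f$, the weight can be divided out, and a H\"older estimate with exponent $1/p$ remains.

The first ingredient in the proof is a \emph{crossing lemma} (Proposition~\ref{prop:cross}). It concerns two subsolutions which vanish outside $D$ and decay at most polynomially from $Q_1$ to $Q_\theta$. It states that a Harnack chain of controlled length leads from the positivity set of the first to the positivity set of the second. Here we use that subsolutions with thin support decay rapidly. This idea is central to the proofs of the boundary Harnack principle by Bass and Burdzy \cite{BB91} and by De Silva and Savin \cite{DS20}. The extension of subsolutions by zero across a kinetic wall is taken from \cite{Sil22}.

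The second ingredient is a convexity argument, which does not depend on the geometry of $D$. Suppose that the left-hand side of \eqref{eq:key} fails to decay at a pair $(z,w)$. Replacing $|\cdot|^p$ by a tangent line produces two linear combinations of $f_1$ and $f_2$, both bounded above by one. Where the first is not small, the second is of order $-p$. For large $p$ this contradicts the crossing lemma.

The proof uses no Carleson estimate, no backward Harnack inequality and no existence theory.

\subsection{Outline}
Section~\ref{sec:prelim} fixes the notation and recalls the interior estimates. Section~\ref{sec:positivity} contains polynomial lower bounds for positive solutions. The crossing lemma is proved in Section~\ref{sec:cross}. In Section~\ref{sec:BH} we prove Theorem~\ref{thm:key}, deduce the main results, and construct the counterexample.

\section{Preliminaries}\label{sec:prelim}

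We use the following notation.
\begin{itemize}
\item We set $Y=\partial_t+v\cdot\nabla_x$ and $\cL f=Yf-\ddiv(A\nabla_vf)-B\cdot\nabla_vf$. Outside $D$ we put $A=I$ and $B=0$.
\item The Galilean translations and the kinetic dilations are
\[
z_0\circ z=(t_0+t,\,x_0+x+tv_0,\,v_0+v),\qquad S_rz=(r^2t,r^3x,rv).
\]
We write $Q_r(z_0)=z_0\circ Q_r$. If $w\in Q_r(z)$, then $Q_s(w)\subset Q_{r+s}(z)$.
\item The norm $\|q\|_{C^\alpha(G)}$ is the least $C$ such that $|q|\le C$ in $G$ and $|q(z)-q(w)|\le Cr^\alpha$ whenever $z\in G$ and $w\in G\cap Q_r(z)$.
\item A \emph{trajectory} is a curve $\Xi(t)=(t,\xi(t),\dot\xi(t))$ with $\xi\in C^2$.
\end{itemize}
For $r\le1$, the change of variables $z\mapsto z_0\circ S_rz$ preserves the form of \eqref{eq:PDE}, the bounds \eqref{eq:ell}, and the classes (S) and (V$_\delta$) with their constants. If $B=0$ and $D$ is of class (S), this is true for all $r>0$.

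\subsection{Weak solutions and the boundary condition}

Let $U$ be relatively open in a cylinder. A \emph{subsolution} in $U$ is a locally bounded function $g$ with $\nabla_vg\in L^2_{\rm loc}(U)$ and $\cL g\le0$ in the sense of distributions. It is a \emph{solution} if $\cL g=0$. Solutions are continuous \cite{GIMV19}.

Mollification in $(t,x)$ commutes with $Y$ and turns $g$ into an $H^1_{\rm loc}$ function. The chain rule then shows that $\Psi(g)$ is a subsolution for every convex nondecreasing Lipschitz function $\Psi$. In particular, our subsolutions are subsolutions in the sense of \cite{GM22}. If $\chi=\chi(t,x)\ge0$ is Lipschitz, then
\begin{equation}\label{eq:product}
\cL(\chi g)\le g\,Y\chi .
\end{equation}

\begin{definition}
A bounded solution $f\ge0$ in $D\cap Q_1$ is \emph{absorbed} if the following holds.
\begin{itemize}
\item For $D$ as in \eqref{eq:V}: $f$ vanishes continuously on $\partial D\cap Q_1$.
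\item For $D$ of class (S): $\nabla_vf\in L^2(D\cap Q_1)$, and for every compact set $K\subset Q_1$,
\begin{equation}\label{eq:bc}
\lim_{\eps\to0}\frac1\eps\int_{K\cap\{0<d<\eps\}}f\,(Yd)_+\,dz=0 .
\end{equation}
\end{itemize}
\end{definition}

Condition \eqref{eq:bc} is the usual condition $f=0$ on $\gamma_-=\{d=0,\ Yd>0\}$. Indeed, $Yd$ does not depend on $x_n$. Testing the equation with $\min(1,d/\eps)\varphi$ shows that the averages in $x_n$ of $f\,Yd$ over $\{0<d<\eps\}$ converge, as distributions, to the boundary flux in Green's formula. They are bounded, so they converge weakly-$*$ in $L^\infty$. Hence \eqref{eq:bc} says that this flux vanishes almost everywhere on $\gamma_-$.

We call $g:Q_r(z_0)\to[0,1]$ \emph{admissible} if it is a subsolution in the whole cylinder, is continuous in $D$, and vanishes outside $D$. For such functions the supremum and the essential supremum over a cylinder agree. The boundary condition enters only through the next lemma.

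\begin{lemma}\label{lem:extension}
Let $f_1,f_2$ be absorbed solutions in $D\cap Q_1$. Let $\ell\le1$ be a linear combination of them, and let $a>0$. Then $g=(\ell-a)_+\one_D$ is admissible in $Q_1$.
\end{lemma}

\begin{proof}
The function $g$ is a subsolution in $D\cap Q_1$. In the case \eqref{eq:V} it vanishes near $\partial D$, and we are done. In the case (S), let $\chi_\eps=\min(1,(d-\eps)_+/\eps)$. By \eqref{eq:product},
\[
\cL(\chi_\eps g)\le C\eps^{-1}(f_1+f_2)(Yd)_+\one_{\{\eps<d<2\eps\}}\qquad\text{in }Q_1 .
\]
The right-hand side tends to zero in $L^1_{\rm loc}$ by \eqref{eq:bc}. Since $\chi_\eps$ does not depend on $v$, both $\chi_\eps g$ and its gradient in $v$ converge in $L^2$.
\end{proof}

\subsection{Regularity estimates}

We need two known estimates: the local bound for subsolutions and the Harnack inequality. They are proved in \cite{GIMV19} and, for the present notion of subsolution, in \cite{GM22}. The first goes back to \cite{PP04}.

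\begin{lemma}\label{lem:interior}
There are $C_0\ge1$ and $\tau_0,\delta_0\in(0,1)$, depending only on $n,\Lambda$, such that the following hold for all $r\le1$.
\begin{itemize}
\item[(i)] If $g\ge0$ is a subsolution in $Q_r(z_0)$, then
\[
\|g\|_{L^\infty(Q_{r/2}(z_0))}\le C_0\Big(\frac1{|Q_r|}\int_{Q_r(z_0)}g^2\,dz\Big)^{1/2}.
\]
\item[(ii)] If $\phi\ge0$ is a solution in $Q_r(z_0)$, then $\phi(z_0\circ S_r(-\tau_0,x,v))\le C_0\,\phi(z_0)$ whenever $|x|,|v|\le\delta_0$.
\end{itemize}
\end{lemma}

By (i), subsolutions with thin support decay at an arbitrarily high rate.

\begin{lemma}\label{lem:thin}
Let $m\ge1$ and $\eta_m=(2^mC_0)^{-2}$. Let $0<r\le R\le1$, and let $g$ be admissible in $Q_R(z_0)$. If $|\{g>0\}\cap Q_\rho(z_0)|\le\eta_m|Q_\rho|$ for all $\rho\in[r,R]$, then $g\le(r/R)^m$ in $Q_{r/2}(z_0)$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:interior}(i) gives $\sup_{Q_{\rho/2}(z_0)}g\le2^{-m}\sup_{Q_\rho(z_0)}g$ for $\rho\in[r,R]$. We apply this with $\rho=R,R/2,\dots$ until we reach a radius in $[r/2,r)$.
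\end{proof}

We will mostly use this fact in the following form.

\begin{lemma}\label{lem:fat}
For $N\ge1$ there is $\eta=\eta(n,\Lambda,N)\in(0,1)$, and there is $c_n=c_n(n)\in(0,1)$, such that the following hold.
\begin{itemize}
\item[(i)] Let $\theta\le\frac14$, $R\le1$ and $2\theta\le r\le\theta^{1/50}R$. Let $g$ be admissible in $Q_R$ with $\sup_{Q_\theta}g\ge\theta^N/2$. Then there is $\rho\in[r,R]$ such that
\[
\big|\{g>0\}\cap Q_\rho\cap\{t\le-\eta\rho^2\}\big|\ge2\eta|Q_\rho| .
\]
\item[(ii)] Let $E\subset Q_\rho$ with $|E|\ge\eta|Q_\rho|$, and let $0\le a\le1/\rho$. Then there are $y\in E$ and $\Delta\in[c_n\eta\rho^3,2\rho^3]$ such that $y+(a\Delta,-\Delta e_n,0)\in E$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $m=50(N+1)$ and $\eta=\eta_m/3$. Since $(r/R)^m\le\theta^{N+1}<\theta^N/2$, Lemma~\ref{lem:thin} yields $\rho\in[r,R]$ with $|\{g>0\}\cap Q_\rho|>3\eta|Q_\rho|$. The part of $Q_\rho$ where $t>-\eta\rho^2$ has measure $\eta|Q_\rho|$.

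(ii) By scaling, we may take $\rho=1$ and $a\le1$. The shear $t\mapsto t+ax_n$ preserves measure and maps $Q_1$ into a fixed bounded set. It turns lines with direction $(a,-e_n,0)$ into lines parallel to the $x_n$-axis. By Fubini's theorem, one of these meets the image of $E$ in a set of length at least $2c_n\eta$. This set contains two points at distance at least $c_n\eta$.
\end{proof}

\subsection{Intrinsic Lipschitz domains}

\begin{lemma}\label{lem:cone}
Let $D$ be an intrinsic Lipschitz domain with $0\in\overline D$. There is $C_L\ge1$, depending only on $L$, such that
\begin{equation}\label{eq:cone}
\psi(t,x,v')\le C_L\big(|t|^{1/2}+|x|^{1/3}+|v'|\big).
\end{equation}
Moreover, on $\{|t|,|x|,|v'|\le1\}$ the Euclidean $C^{1/3}$ norm of $\max(\psi,-2)$ is bounded in terms of $L$.
\end{lemma}

\begin{proof}
Let $a=\psi(t,x,v')>0$. Since $\psi(0)\le0$, condition \eqref{eq:Lip} gives
\[
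a\le L\big(|t|^{1/2}+|x|^{1/3}+(|t||v'|)^{1/3}+(|t|a)^{1/3}+|v'|\big),
\]
and \eqref{eq:cone} follows from Young's inequality. To compare $\max(\psi,-2)$ at two points, we apply \eqref{eq:Lip} with $(s,y,w)$ lying over the point where $\psi$ is larger. Either $w_n\le-2$ and there is nothing to prove, or $|w|$ is bounded by \eqref{eq:cone}.
\end{proof}

\section{Propagation of positivity}\label{sec:positivity}

In this section we show that \eqref{eq:finite} holds at all points considered in Theorems~\ref{thm:spatial} and \ref{thm:joint}. We begin with a standard Harnack chain argument.

\begin{lemma}\label{lem:chain}
Let $K\ge1$, and let $\Xi$ be a trajectory on $[t_1,t_2]$ with $|\ddot\xi|\le K$. Let $\phi\ge0$ be a solution in a set that contains $Q_{1/K}(\Xi(t))$ for all $t\in[t_1,t_2]$. Then
\[
\phi(\Xi(t_1))\le C_1^{\,1+K^2(t_2-t_1)}\phi(\Xi(t_2)),\qquad C_1=C_1(n,\Lambda).
\]
\end{lemma}

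\begin{proof}
We divide $[t_1,t_2]$ into $\lceil K^2(t_2-t_1)/(\tau_0\delta_0^2)\rceil$ intervals of equal length $\tau_0r^2$. Then $r\le\delta_0/K$. By Taylor's formula, $\Xi(t-\tau_0r^2)=\Xi(t)\circ S_r(-\tau_0,x,v)$ with $|x|,|v|\le Kr\le\delta_0$. So Lemma~\ref{lem:interior}(ii) applies on each interval.
\end{proof}

In class (S), the condition on the cylinders can be checked without any information on $\partial_t\psi$. Indeed, let $|\ddot\xi|\le K$ on $[t-K^{-2},t]$. A point of $Q_{1/K}(\Xi(t))$ with time $t'$ has position within $2K^{-3}$ of $\xi(t')$. Since $|\nabla_xd|\le1+L$,
\begin{equation}\label{eq:tube}
d(t',\xi(t'))>2(1+L)K^{-3}\ \text{ for all }t'\in[t-K^{-2},t]\quad\Longrightarrow\quad Q_{1/K}(\Xi(t))\subset D .
\end{equation}

Next we follow a self-similar trajectory. For $|\lambda|\ge1$ and $s>0$, let
\[
\omega_\lambda(s)=\big(-s,\ \lambda s^{3/2}e_n,\ -\tfrac32\lambda s^{1/2}e_n\big).
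\]

\begin{lemma}\label{lem:spine}
Let $\phi\ge0$ be a solution in $D\cap Q_1$, let $z\in D\cap Q_{1/2}$, and let $c,s_0\in(0,1)$. Assume that $Q_{c\sqrt s}(z\circ\omega_\lambda(s))\subset D\cap Q_1$ for $0<s\le s_0$, and that $\phi(z\circ\omega_\lambda(s_0))\ge c_1>0$. Then $\phi(z)>0$ and
\[
\sup_{D\cap Q_r(z)}\phi\ge c_2c_1r^\beta\qquad\text{for all }r\in(0,\tfrac12].
\]
Here $\beta>0$ depends only on $n,\Lambda,\lambda,c$, and $c_2>0$ depends in addition on $s_0$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:chain} to the piece of $z\circ\omega_\lambda$ with parameter in $[s/4,s]$, taking $K=2(|\lambda|+c^{-1})s^{-1/2}$. This gives $\phi(z\circ\omega_\lambda(s/4))\ge2^{-\beta}\phi(z\circ\omega_\lambda(s))$. Since $\omega_\lambda(s)\in Q_{2|\lambda|\sqrt s}$, the lower bound follows by iteration.

The trajectory from $z\circ\omega_\lambda(s)$ to $z$ given by a cubic polynomial stays in $Q_{C\sqrt s}(z)$. For $s=4^{-k}s_0$ with $k$ large, we have $Q_{2C\sqrt s}(z)\subset D\cap Q_1$. Hence $\phi(z)>0$ by Lemma~\ref{lem:chain}.
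\end{proof}

\begin{proposition}\label{prop:lower}
One can choose $\rho$ in Theorem~\ref{thm:spatial}, and $\rho$ and $z_*$ in Theorem~\ref{thm:joint}, so that the following holds. Let $G=\cN_M\cap Q_{\rho/2}$ in the first case and $G=D\cap Q_\rho$ in the second. Then every $z\in G$ satisfies $f_2(z)>0$ and
\[
\sup_{D\cap Q_r(z)}f_2\ge c\,c_0\,r^\beta\qquad\text{for all }r\in(0,\tfrac12].
\]
The constants $\beta,c>0$ depend only on $n,\Lambda,L$ and, in the first case, on $M$. Condition \eqref{eq:onesided} is not needed.
\end{proposition}

\begin{proof}
In both cases we verify the hypotheses of Lemma~\ref{lem:spine}.

\textbf{Case 1: class (S).} Let $\lambda=M+1$ and $s_0=\rho^2/4$, where $\rho=\rho(L,M)$ is small. Let $z=(t,x,v)\in G$, and let $\xi_z(t-s)=x-sv+\lambda s^{3/2}e_n$ be the position of $z\circ\omega_\lambda(s)$. By \eqref{eq:NM},
\[
d(t-s,\xi_z(t-s))\ge s^{3/2}\qquad\text{for }0<s\le1 .
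\]
Hence \eqref{eq:tube}, with $K=(c\sqrt s)^{-1}$ and $c=c(L,M)$ small, gives the required inclusion of cylinders.

It remains to join $z_*$ to $z\circ\omega_\lambda(s_0)$. Let $0\le\varphi\le1$ be smooth, equal to $1$ on $(-\infty,-\frac34\rho^2]$ and to $0$ on $[-\frac12\rho^2,\infty)$, with $|\dot\varphi|\le C\rho^{-2}$. On $[-2\rho^2,t-s_0]$ set
\[
\xi=\xi_z+\varphi\,(\rho^{5/2}e_n-\xi_z).
\]
Its trajectory passes through $z_*$ and ends at $z\circ\omega_\lambda(s_0)$. On this interval $|\xi_z|\le C\lambda\rho^3$. So, for small $\rho$, we have $|\dot\xi|\le C\rho^{1/2}$ and
\[
d(\cdot,\xi)\ge d(\cdot,\xi_z)+\varphi\big(\rho^{5/2}-(1+L)|\xi_z|\big)\ge\rho^3/8 .
\]
By \eqref{eq:tube} and Lemma~\ref{lem:chain}, with $K=K(L,M)$, we get $f_2(z\circ\omega_\lambda(s_0))\ge c\,c_0$.

\textbf{Case 2: intrinsic Lipschitz domains.} The open set
\[
\Gamma=\{v_n>C_L(|t|^{1/2}+|x|^{1/3}+|v'|)\}
\]
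is invariant under the dilations $S_r$. By \eqref{eq:cone} and translation invariance, $z\circ\Gamma\subset D$ for all $z\in\overline D$. Fix $\lambda\le-1$ with $\frac32|\lambda|>C_L(1+|\lambda|^{1/3})$. Then $\omega_\lambda(1)\in\Gamma$. By scaling, there is $c\in(0,1)$ such that $Q_{c\sqrt s}(\omega_\lambda(s))\subset\Gamma$ for all $s>0$. This gives the inclusion of cylinders for $s_0=(8\lambda)^{-2}$ and all $z\in D\cap Q_{1/2}$.

Let $z_*=\omega_\lambda(s_0)\in\Gamma\cap Q_{1/4}$. If $\rho$ is small and $z\in Q_\rho$, then $z\circ\omega_\lambda(s_0/2)$ is close to $\omega_\lambda(s_0/2)$. Adding a small cubic polynomial to the trajectory $\omega_\lambda$, we can therefore join $z_*$ to $z\circ\omega_\lambda(s_0/2)$ within a fixed compact subset of $\Gamma\cap Q_{1/2}$. Lemma~\ref{lem:chain} gives $f_2(z\circ\omega_\lambda(s_0/2))\ge c\,c_0$, and Lemma~\ref{lem:spine} applies with $s_0/2$ in place of $s_0$.
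\end{proof}

\section{The crossing lemma}\label{sec:cross}

This section contains the geometric part of the proof. Its main result reads as follows.

\begin{proposition}\label{prop:cross}
For every $N\ge1$ there are $\delta=\delta(n,\Lambda,N)>0$, and $\theta\in(0,\frac14]$ and $H\ge1$ depending only on $n,\Lambda,L,N$, with the following property. Let $D$ be of class \textup{(S)} or \textup{(V$_\delta$)} with $0\in\overline D$. Let $g_1,g_2$ be admissible in $Q_1$, with
\[
\sup_{Q_\theta}g_i\ge\theta^N,\qquad i=1,2 .
\]
Then there are $y_1,y_2\in D\cap Q_1$ such that $g_1(y_1)>0$, $g_2(y_2)>0$, and
\begin{equation}\label{eq:cross}
\phi(y_1)\le H\phi(y_2)\qquad\text{for every solution }\phi\ge0\text{ in }D\cap Q_1 .
\end{equation}
\end{proposition}

No boundary condition is imposed on $\phi$. Throughout this section, $\eta$ is the constant of Lemma~\ref{lem:fat}. The constants $c,C$ depend only on $n,\Lambda,L,N$, and $\theta$ is taken small in terms of these parameters. We write $y_i=(t_i,x_i,v_i)$.

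\subsection{Spatial Lipschitz domains}

The difficulty in class (S) is that the wall may oscillate arbitrarily fast in time. We first show that the wall cannot have been very high shortly before a point at which a subsolution is not small.

\begin{lemma}\label{lem:shield}
Let $D$ be of class \textup{(S)}, let $z=(t,x,v)$, and let $0<s\le\sigma^2\le1$. Let $g$ be admissible in $Q_\sigma(z)$. If $d(t-s,x-sv)<-(1+L)\sigma^3$, then for every $m\ge1$,
\[
g\le\eta_m^{-m/2}\big(\sqrt s/\sigma\big)^m\qquad\text{in }Q_{\sqrt s/2}(z).
\]
\end{lemma}

\begin{proof}
Let $r=\sqrt{s/\eta_m}$. We may assume $r<\sigma$. By hypothesis, $d<0$ on the closure of the slice of $Q_\sigma(z)$ at time $t-s$. Thus $g$ vanishes on all slices with time close to $t-s$. Let $\tilde g$ be equal to $g$ after time $t-s$ and to zero before. By \eqref{eq:product} with a cutoff in time, $\tilde g$ is admissible. For $\rho\ge r$, the set $\{\tilde g>0\}$ occupies a fraction at most $s/\rho^2\le\eta_m$ of $Q_\rho(z)$. We conclude by Lemma~\ref{lem:thin}.
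\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cross} in class \textup{(S)}]
\textbf{Step 1: the height of the wall.} Let $z=(t,x,v)\in Q_{1/2}$ satisfy $g_i(z)\ge\theta^N/2$ for $i=1$ or $i=2$. Then
\begin{equation}\label{eq:free}
d(t-s,x-sv)\ge-(1+L)\theta^{-1/10}s^{3/2}\qquad\text{for }0\le s\le\theta .
\end{equation}
Otherwise Lemma~\ref{lem:shield}, with $\sigma=\theta^{-1/30}\sqrt s$ and $m=30(N+1)$, would give $g_i(z)\le C\theta^{N+1}<\theta^N/2$.

There is such a point $z$ in $Q_\theta$. For $0\le s\le\theta^{1.8}$ it satisfies $|x-sv|\le2\theta^{2.8}$. Therefore \eqref{eq:free} implies
\begin{equation}\label{eq:height}
d(t,0)\ge-C\theta^{2.6}\qquad\text{for }-\theta^{1.8}\le t\le-\theta^2 .
\end{equation}

\textbf{Step 2: the choice of $y_1$ and $y_2$.} We apply Lemma~\ref{lem:fat}(i) to $(g_i-\theta^N/2)_+$. This gives radii
\[
\rho_1\in[\theta^{0.92},\theta^{0.9}],\qquad\rho_2\in[\theta^{0.98},\theta^{0.96}]
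\]
such that the sets $E_i=\{g_i>\theta^N/2\}\cap Q_{\rho_i}\cap\{t\le-\eta\rho_i^2\}$ satisfy $|E_i|\ge2\eta|Q_{\rho_i}|$. By Lemma~\ref{lem:fat}(ii) with $a=\rho_i^{-1/2}$, there are points
\[
y_i\in E_i,\qquad\hat y_i=(t_i+\tau_i,\ x_i-\Delta_ie_n,\ v_i)\in E_i,
\]
where $c\rho_i^3\le\Delta_i\le2\rho_i^3$ and $\tau_i=\rho_i^{-1/2}\Delta_i$. In particular,
\begin{equation}\label{eq:sizes}
c\theta^{2.45}\le\tau_i\le2\theta^{2.25},\qquad\Delta_i\ge\theta^{1/2}\tau_i,\qquad\Delta_i\ge2\theta^3 .
\end{equation}
The point $\hat y_i$ is later and lower than $y_i$, and this keeps the wall away from $y_i$ for some time. We claim that
\begin{equation}\label{eq:clear}
d(t,x)\ge\theta^3\qquad\text{if }|t-t_i|\le\tau_i\ \text{ and }\ |x-x_i|\le\theta^{3/4}\tau_i .
\end{equation}
To see this, we use \eqref{eq:free} at $\hat y_i$ with $s=t_i+\tau_i-t\in[0,2\tau_i]$. Since $\partial_{x_n}d=1$ and $|v_i|\le\rho_i$, we obtain
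\[
d(t,x)\ge\Delta_i-(1+L)\big(\theta^{-1/10}(2\tau_i)^{3/2}+2\rho_i\tau_i+\theta^{3/4}\tau_i\big)\ge\Delta_i-C\theta^{3/4}\tau_i .
\]
By \eqref{eq:sizes}, this is at least $\Delta_i/2\ge\theta^3$.

\textbf{Step 3: a trajectory from $y_1$ to $y_2$.} Since $\rho_2\le\theta^{0.04}\rho_1$, we have
\[
\tfrac12\eta\rho_1^2\le t_2-t_1\le\rho_1^2,\qquad\tau_1+\tau_2<t_2-t_1,\qquad[t_1,t_2]\subset[-\theta^{1.8},-\theta^2].
\]
Let $\xi_0$ be the cubic polynomial with $\xi_0(t_i)=x_i$ and $\dot\xi_0(t_i)=v_i$ for $i=1,2$. On $J=[t_1-\tau_1,t_2]$ it satisfies
\[
|\xi_0|\le C\rho_1^3,\qquad|\dot\xi_0|\le C\rho_1\le\theta^{3/4},\qquad|\ddot\xi_0|\le C\rho_1^{-1}.
\]
By \eqref{eq:sizes}, there is $\varphi\in C_c^\infty((t_1,t_2))$ with $0\le\varphi\le1$, $\varphi=1$ on $[t_1+\tau_1,t_2-\tau_2]$, $|\dot\varphi|\le C\theta^{-2.45}$ and $|\ddot\varphi|\le C\theta^{-4.9}$. We lift $\xi_0$ over the wall by setting
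\[
\xi=\xi_0+\theta^{5/2}\varphi\,e_n .
\]
The trajectory of $\xi$ joins $y_1$ to $y_2$. It satisfies $|\dot\xi|\le C\theta^{0.05}$ and $|\ddot\xi|\le\theta^{-3}$, and it stays in $Q_{1/2}$.

If $t\in J$ is within $\tau_i$ of $t_i$, then $d(t,\xi(t))\ge d(t,\xi_0(t))\ge\theta^3$ by \eqref{eq:clear}. At all other times in $J$ we have $\varphi=1$, and \eqref{eq:height} gives
\[
d(t,\xi(t))\ge\theta^{5/2}-C\theta^{2.6}-C\theta^{2.7}\ge\theta^3 .
\]
Hence \eqref{eq:tube} and Lemma~\ref{lem:chain} apply with $K=\theta^{-3}$. This proves \eqref{eq:cross} with $H=C_1^{1+\theta^{-6}}$.
\end{proof}

\subsection{Boundaries depending on all variables}

Let now $D$ be an intrinsic Lipschitz domain with $0\in\overline D$. Here the obstacle is of a different kind. The constraint $v_n>\psi$ can prevent a particle from ever reaching points with smaller $x_n$. So we must choose $y_1$ among the points from which $Q_\theta$ can be reached.

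We fix $b=(100C_L)^{-1}$ and set
\[
h=v_n-\max(\psi,-2),\qquad Z=\{|t|\le b^2,\ |x|\le b^3,\ |v'|\le3b,\ |v_n|\le\tfrac12\}.
\]
On $\{|t|,|x|,|v|\le1\}$ the domain is given by $h>0$, and by Lemma~\ref{lem:cone} the $C^{1/3}$ norm of $h$ is bounded in terms of $L$. By \eqref{eq:cone},
\begin{equation}\label{eq:hZ}
h\ge v_n-\tfrac1{20}\qquad\text{in }Z .
\end{equation}
A \emph{polygon} is a continuous, piecewise affine function $\xi$ of time. Conditions on $\dot\xi$ refer to both one-sided derivatives. The next lemma says that polygons can be used for Harnack chains, whatever their number of vertices.

\begin{lemma}\label{lem:polygon}
Let $0<\mu<\frac1{10}$ and $Z_\mu=Z\cap\{h\ge\mu\}$. Let $y_1,y_2\in Z_\mu$ with $t_1+\mu\le t_2\le0$. Assume that there is a polygon $\xi$ with $\xi(t_i)=x_i$ and $(t,\xi(t),\dot\xi(t))\in Z_\mu$ on $[t_1,t_2]$. Then \eqref{eq:cross} holds with $H=H(n,\Lambda,L,\mu)$.
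\end{lemma}

\begin{proof}
For fixed $(t,x)$, the slice of $Z_\mu$ is path connected. Indeed, one can increase $v_n$ to $\frac12$ and then move freely in $v'$, by \eqref{eq:hZ}. We replace each jump of $\dot\xi$ by a fast run through the corresponding slice. We do the same at the endpoints, so that the velocity starts at $v_1$ and ends at $v_2$. After smoothing this velocity and integrating it, we obtain a trajectory $\Xi$. For any given $\nu>0$, we can arrange that $\Xi$ stays within distance $\nu$ of $Z_\mu$ and that its endpoints are within $\nu$ of $y_1$ and $y_2$.

Let $(\tilde h,\tilde y_1,\tilde y_2)$ be any triple satisfying the hypotheses of the lemma and lying within $\nu$ of $(h,y_1,y_2)$, where we use the uniform norm for $h$. An affine change of time and the addition of a cubic polynomial turn $\Xi$ into a trajectory from $\tilde y_1$ to $\tilde y_2$. Since the velocity along $\Xi$ is bounded by one and $t_2-t_1\ge\mu$, this moves each point of $\Xi$ by at most $C(\mu)\nu$. Hence, if $\nu=\nu(n,L,\mu)$ is small, the new trajectory lies in $Q_{3/4}\cap\{\tilde h\ge\mu/2\}$. Its acceleration is bounded in terms of that of $\Xi$.

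The number $\nu$ does not depend on $\Xi$. By the Arzel\`a--Ascoli theorem, the set of all triples satisfying the hypotheses has a finite $\nu$-net. So finitely many trajectories $\Xi$ suffice, and Lemma~\ref{lem:chain} applies with $K=K(n,L,\mu)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cross} in class \textup{(V$_\delta$)}]
We set $\delta=c_n\eta/8$ and $\mu=\theta^{2N+2}$. Since $\partial_{v_n}h=1$,
\begin{equation}\label{eq:strip}
|\{0<h<\mu\}\cap Q_r|\le C\mu r^{-1}|Q_r| .
\end{equation}

\textbf{Step 1: a cutoff to the past of $Q_\theta$.} Let $T=\{|t|<2\theta^2,\ |x|<2\theta^3\}$. Let $P\subset\{t>-\frac12\}$ consist of $T$ and of all points $(t,x)$ from which $T$ can be reached, forward in time, by a polygon with $|\dot\xi|<b$ and $h(\cdot,\xi,\dot\xi)>-\mu$. The set $P$ is open. Fix $0<\nu\le\theta^3$ so small that translations in $(t,x)$ of length at most $3\nu$ change $h$ by less than $\mu$. Let $\chi(t,x)$ be a mollification of $\one_P$ with radius $\nu$. Then $0\le\chi\le1$, and $\chi=1$ on $Q_\theta$.

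Let $(t,x,v)\in D\cap Q_b$, and let $(\tilde t,\tilde x)$ be within $\nu$ of $(t,x)$. Then $h(\tilde t+s,\tilde x+sv,v)>-\mu$ for $|s|\le\nu$. A piece of this segment can be put in front of any polygon that starts on it. Hence $s\mapsto\one_P(\tilde t+s,\tilde x+sv)$ is nonincreasing for $|s|\le\nu$. It follows that $Y\chi\le0$ in $D\cap Q_b$. By \eqref{eq:product}, $\chi g_1$ is admissible in $Q_b$.

By translating polygons, we also see the following. From any point with $\chi>0$ and $-b^2<t<-3\theta^2$ there starts a polygon $\xi$ such that
\begin{equation}\label{eq:past}
|\dot\xi|<b,\qquad h(\cdot,\xi,\dot\xi)>-2\mu,\qquad\xi\text{ ends in }\{|t|\le3\theta^2,\ |x|\le3\theta^3\}.
\end{equation}

\textbf{Step 2: the choice of $y_1$ and $y_2$.} We apply Lemma~\ref{lem:fat}(i) to $\chi g_1$ and use \eqref{eq:strip}. This gives $\rho\in[\theta^{1/2},\theta^{1/4}]$ such that
\[
E=\{\chi g_1>0\}\cap\{h\ge\mu\}\cap Q_\rho\cap\{t\le-\eta\rho^2\}
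\]
has measure at least $\eta|Q_\rho|$. By Lemma~\ref{lem:fat}(ii) with $a=0$, there are $y_1\in E$ and $\Delta_1\in[c_n\eta\rho^3,2\rho^3]$ with $(t_1,x_1+\Delta_1e_n,v_1)\in E$. Let $\xi$ be a polygon as in \eqref{eq:past} that starts at $(t_1,x_1+\Delta_1e_n)$.

By Lemma~\ref{lem:interior}(i), the set $\{g_2>0\}$ occupies a fraction at least $C_0^{-2}\theta^{2N}$ of $Q_{2\theta}$. By \eqref{eq:strip}, there is $y_2\in Q_{2\theta}$ with $g_2(y_2)>0$ and $h(y_2)\ge\mu$.

\textbf{Step 3: a polygon from $y_1$ to $y_2$.} Let $\bar t=-8\theta^2$ and $\tau=t_2-\bar t\in(4\theta^2,8\theta^2]$. For small $\theta$ we have $\frac12\eta\rho^2\le\bar t-t_1\le\rho^2$ and $\tau/4\le\Delta_1/2$. Let $\Delta(t)$ be the affine function with $\Delta(t_1)=\Delta_1$ and $\Delta(\bar t)=\tau/4$. On $[t_1,\bar t]$,
\[
0<\Delta\le2\rho^3,\qquad\tfrac12c_n\eta\rho\le-\dot\Delta\le4\rho/\eta .
\]
On this interval we follow $\xi$ from behind and catch up slowly, by setting $\tilde\xi=\xi-\Delta e_n$. Then $\tilde\xi(t_1)=x_1$, and $(t,\tilde\xi,\dot{\tilde\xi})\in Z$ for small $\theta$. Condition \eqref{eq:onesided} also holds for $\max(\psi,-2)$. Together with \eqref{eq:past}, it gives
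\[
h(t,\tilde\xi,\dot{\tilde\xi})\ge-2\mu-\dot\Delta-\delta\Delta^{1/3}\ge-2\mu+\tfrac12c_n\eta\rho-2\delta\rho\ge\mu .
\]
This is the only place where \eqref{eq:onesided} is used.

On $[\bar t,t_2]$ we continue $\tilde\xi$ by the segment that ends at $x_2$. Its velocity is
\[
\frac{x_2-\xi(\bar t)}{\tau}+\frac14e_n .
\]
By \eqref{eq:past}, $|x_2-\xi(\bar t)|\le11b\theta^2+11\theta^3\le3b\tau$. So this segment, with its velocity, lies in $Z$, and $h\ge\frac14-3b-\frac1{20}\ge\mu$ along it by \eqref{eq:hZ}. Lemma~\ref{lem:polygon} now yields \eqref{eq:cross}.
\end{proof}

\section{Boundary Harnack estimates}\label{sec:BH}

\subsection{Decay of the weighted oscillation}

The following argument uses only the conclusions of Lemma~\ref{lem:extension} and Proposition~\ref{prop:cross}. It therefore works in any open set in which these hold at all scales.

\begin{proof}[Proof of Theorem~\ref{thm:key}]
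Let $\delta,\theta,H$ be given by Proposition~\ref{prop:cross} with $N+1$ in place of $N$. Set
\[
\eps=\theta^N,\qquad p=3+16H\eps^{-2}.
\]
Let $W(z,w)$ denote the left-hand side of \eqref{eq:key}, and let $\cW(r)$ be its supremum over $z,w\in D\cap Q_r$. Since $0\le u\le1$, we have $\cW(1)\le\|f\|^2_{L^\infty}$. We claim that
\begin{equation}\label{eq:decay}
\cW(\theta)\le\eps\,\cW(1).
\end{equation}
By scaling, \eqref{eq:decay} implies $\cW(\theta^k)\le\theta^{kN}\cW(1)$ for all $k$. This gives \eqref{eq:key} with $C=\theta^{-N}$.

Suppose that \eqref{eq:decay} fails. After multiplying $f_1$ and $f_2$ by the same constant, we have $\cW(1)=1$ and $W(z,w)>\eps$ for some $z,w\in D\cap Q_\theta$. Exchanging $z$ and $w$ if necessary, we may assume $f(z)\ge f(w)$. Exchanging $f_1$ and $f_2$ replaces $u$ by $1-u$, so we may also assume $\sigma:=u(z)-u(w)>0$.

\textbf{Step 1: two linear minorants.} For $y\in D\cap Q_1$, define
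\begin{align*}
\ell_1(y)&=\sigma^pf(w)f(y)\Big(1+\frac p\sigma\big(u(y)-u(z)\big)\Big),\\
\ell_2(y)&=\sigma^pf(z)f(y)\Big(1+\frac p\sigma\big(u(w)-u(y)\big)\Big),
\end{align*}
and $\ell_i(y)=0$ if $f(y)=0$. Since $fu=f_1$, both functions are linear combinations of $f_1$ and $f_2$. The convexity inequality $|s|^p\ge\sigma^p+p\sigma^{p-1}(s-\sigma)$ gives
\[
\ell_1(y)\le W(y,w)\le1,\qquad\ell_2(y)\le W(z,y)\le1 .
\]
Moreover, $\ell_1(z)=\ell_2(w)=W(z,w)>\eps$.

\textbf{Step 2: the crossing lemma.} By Lemma~\ref{lem:extension}, the functions $g_i=(\ell_i-\eps/2)_+\one_D$ are admissible. They satisfy $\sup_{Q_\theta}g_i\ge\eps/2\ge\theta^{N+1}$. Proposition~\ref{prop:cross} provides points $y_1,y_2$ with $\ell_i(y_i)>\eps/2$ for which \eqref{eq:cross} holds. We apply \eqref{eq:cross} to the nonnegative solution $1-\ell_2$ and find
\begin{equation}\label{eq:upper}
-\ell_2(y_1)\le1-\ell_2(y_1)\le H\big(1-\ell_2(y_2)\big)\le H .
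\end{equation}

\textbf{Step 3: a lower bound for $-\ell_2(y_1)$.} Let
\[
a=\sigma^pf(w)f(y_1)>0,\qquad X=\frac p\sigma\big(u(y_1)-u(z)\big).
\]
Then $a(1+X)=\ell_1(y_1)>\eps/2$, and in particular $X>-1$. We claim that $a\ge\eps^2/16$. This is clear if $X\le0$. If $X>0$, then
\[
1\ge W(y_1,w)=a\Big(1+\frac Xp\Big)^p\ge a\Big(1+\frac X2\Big)^2\ge\frac{a(1+X)^2}4\ge\frac{\eps^2}{16a},
\]
which proves the claim. Finally, $u(w)-u(y_1)=-\sigma-\sigma X/p$. Using $f(z)\ge f(w)$, we obtain
\[
-\ell_2(y_1)=\sigma^pf(z)f(y_1)\,(p+X-1)\ge a(p-2)\ge\frac{\eps^2}{16}(p-2)>H .
\]
This contradicts \eqref{eq:upper}.
\end{proof}

\subsection{Expansions at points of finite order}

\begin{proposition}\label{prop:expansion}
The statement of Theorem~\ref{thm:expansion} holds in class \textup{(S)}, and also in class \textup{(V$_\delta$)} for some $\delta=\delta(n,\Lambda,\beta)>0$.
\end{proposition}

\begin{proof}
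Let $m=\beta+1$. Let $\delta$ and $p$ be given by Theorem~\ref{thm:key} with $N=3m+1$, and set $\alpha=1/p$. We write $q=f_1/f_2$ wherever $f_2>0$.

\textbf{Step 1: a two-point estimate.} We claim that there is $r_0=r_0(n,\Lambda,L,\beta)\in(0,\frac12]$ with the following property. Let $r\le r_0$ and $z,w\in D\cap Q_r(z_0)$, with $f_2(w)\ge r^m$ and $f_1(z)+f_2(z)\ge r^m$. Then $f_2(z)>0$ and
\begin{equation}\label{eq:twopoint}
|q(z)-q(w)|\le Cr^\alpha\big(1+q(w)\big).
\end{equation}
To prove this, let $\lambda=(1+q(w))^{-1}\in[r^m/2,1]$, $f=\lambda f_1+f_2$ and $u=\lambda f_1/f$. Then
\[
f\le2,\qquad f(w)\ge r^m,\qquad f(z)\ge r^{2m}/2,\qquad u(w)\le\tfrac12 .
\]
Theorem~\ref{thm:key}, applied to $\lambda f_1$ and $f_2$ in $Q_{1/2}(z_0)$, gives $|u(z)-u(w)|\le Cr^\alpha$. For small $r_0$ it follows that $u(z)\le\frac34$, and so $f_2(z)>0$. Since $\lambda q=u/(1-u)$, and this function of $u$ is Lipschitz on $[0,\frac34]$, we obtain \eqref{eq:twopoint}.

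\textbf{Step 2: conclusion.} We decrease $r_0$ so that $2^{m+1}r_0\le c_0$, and set $r_k=2^{-k}r_0$. By \eqref{eq:finite}, there are $w_k\in D\cap Q_{r_k}(z_0)$ with $f_2(w_k)\ge\frac12c_0r_k^\beta\ge(2r_k)^m$. Then \eqref{eq:twopoint} gives
\[
|q(w_{k+1})-q(w_k)|\le Cr_k^\alpha\big(1+q(w_k)\big).
\]
We have $q(w_0)\le r_0^{-m}$ and $\prod_k(1+Cr_k^\alpha)<\infty$. Hence $q(w_k)\le C$ for all $k$, and there is $\kappa\in[0,C]$ with $|q(w_k)-\kappa|\le Cr_k^\alpha$.

Let $z\in D\cap Q_{r_k}(z_0)$. If $f_1(z)+f_2(z)<r_k^m$, then $|f_1(z)-\kappa f_2(z)|\le Cr_k^m$. Otherwise, \eqref{eq:twopoint} with $w=w_k$ gives $|f_1(z)-\kappa f_2(z)|\le Cr_k^\alpha f_2(z)$. This proves \eqref{eq:expansion} for $r=r_k$. The case of general $r\le\frac12$ follows by increasing $C$. The last assertion of Theorem~\ref{thm:expansion} follows from \eqref{eq:expansion} and \eqref{eq:finite}.
\end{proof}

\subsection{Proofs of the main results}

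Theorem~\ref{thm:expansion} is contained in Proposition~\ref{prop:expansion}.

\begin{proof}[Proof of Theorems~\ref{thm:spatial} and \ref{thm:joint}]
Let $G$ and $\beta$ be as in Proposition~\ref{prop:lower}. For Theorem~\ref{thm:joint}, the exponent $\beta$ does not depend on $\delta$, and we take $\delta=\delta(n,\Lambda,\beta)$ from Proposition~\ref{prop:expansion}. Then \eqref{eq:expansion} holds at every $z\in G$, with uniform constants and with some $\kappa_z\in[0,C]$. We evaluate it at $z$ and let $r\to0$. Since $f_2(z)>0$, this gives $\kappa_z=f_1(z)/f_2(z)$. In particular, the quotient is bounded on $G$.

Let $z\in G$ and $w\in G\cap Q_r(z)$ with $r\le\frac14$. By Proposition~\ref{prop:lower}, there is a point $y\in D\cap Q_r(w)\subset Q_{2r}(z)$ with $f_2(y)\ge c\,c_0r^\beta$. The expansions at $z$ and at $w$, both evaluated at $y$, give
\[
|\kappa_z-\kappa_w|\,f_2(y)\le C\big(r^\alpha f_2(y)+r^{\beta+1}\big).
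\]
Hence $|\kappa_z-\kappa_w|\le Cr^\alpha$. For $r>\frac14$ this bound follows from the boundedness of the quotient.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Liouville}]
After a translation in $x_n$ we have $0\in\overline D$. Let $f=f_1+f_2$, and choose $k\ge0$ such that $f\le CR^k$ in $D\cap Q_R$ for $R\ge1$. We apply Theorem~\ref{thm:key} with $N=2k+1$ to the functions $f_i(S_R\,\cdot)$. For fixed $z,w$ and large $R$, we get $|u(z)-u(w)|^pf(z)f(w)\le C_{z,w}R^{-1}$. Hence $u=f_1/f$ is constant on $\{f>0\}$.
\end{proof}

\subsection{Sharpness of the one-sided condition}\label{subsec:sharp}

In the domain of Theorem~\ref{thm:counter}, particles can cross $\{x_n=0\}$ in only one direction. We show that the two sides carry different boundary profiles, and that the downstream profile vanishes more slowly. Cube roots of negative numbers are taken to be real.

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
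All functions will depend only on $(x_n,v_n)$, which we denote by $(x,v)$.

\textbf{Step 1: the function $\psi=c\,x^{1/3}$ satisfies \eqref{eq:Lip} for every $c\in\R$.} Let $a=x^{1/3}$ and $\tilde a=y^{1/3}$. We have $a^2+a\tilde a+\tilde a^2\ge\max\big(\frac14(a-\tilde a)^2,\frac34\tilde a^2\big)$, and therefore
\[
|x-y|\ge\tfrac14|a-\tilde a|^3,\qquad|x-y|\ge\tfrac14|a-\tilde a|^2|\tilde a| .
\]
If $|(t-s)c\tilde a|\le\frac12|x-y|$, the first inequality gives $|a-\tilde a|\le2|x-y-(t-s)c\tilde a|^{1/3}$. Otherwise, the second gives $|a-\tilde a|^2\le8|c||t-s|$. This proves \eqref{eq:Lip}. Our domain corresponds to $c=-\zeta_0$, where $\zeta_0=12^{1/3}$.

\textbf{Step 2: a family of homogeneous solutions.} Let $\zeta=vx^{-1/3}$. In $\{x>0\}$, the function $x^{\beta/3}F(\zeta)$ solves $v\partial_xf=\partial_v^2f$ if and only if
\begin{equation}\label{eq:ODE}
3F''+\zeta^2F'-\beta\zeta F=0 .
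\end{equation}
A direct computation shows that $k(x,v)=x^{-2/3}e^{-v^3/(9x)}\one_{\{x>0\}}$ is a smooth solution in $\{v>0\}$. For $\beta\in[0,4]$, the same is therefore true of
\[
\Phi_\beta(x,v)=\int_0^\infty s^{(\beta-1)/3}\,k(x-s,v)\,ds .
\]
This function vanishes for $x\le0$. For $x>0$ it equals $x^{\beta/3}F_\beta(\zeta)$, where
\[
F_\beta(\zeta)=\int_0^1(1-s)^{(\beta-1)/3}s^{-2/3}e^{-\zeta^3/(9s)}\,ds .
\]
On $[0,\infty)$ the function $F_\beta$ is positive and decreasing, and it tends to zero at infinity. We extend it to $\R$ as a solution of the linear equation \eqref{eq:ODE}. The extension is continuous in $(\beta,\zeta)$. In this way $\Phi_\beta$ becomes a smooth solution in $\{v>0\}\cup\{x>0\}$, a set which contains $D$.

\textbf{Step 3: the choice of $\beta$.} For $\beta=0$, equation \eqref{eq:ODE} shows that $F_0'$ has constant sign. So $F_0$ is decreasing and positive on all of $\R$.

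For $\beta=4$, equation \eqref{eq:ODE} also has the solution $\zeta(12+\zeta^3)$, with consecutive zeros $-\zeta_0$ and $0$. This solution is linearly independent of $F_4$. By Sturm's separation theorem, $F_4$ changes sign in $(-\zeta_0,0)$.

By continuity, there is $\beta\in(0,4)$ with $\min_{[-\zeta_0,0]}F_\beta=0$. We have $F_\beta(0)>0$, and $F_\beta$ has no double zeros. Hence
\begin{equation}\label{eq:Fbeta}
F_\beta(-\zeta_0)=0,\qquad F_\beta'(-\zeta_0)>0,\qquad F_\beta>0\ \text{ on }(-\zeta_0,\infty).
\end{equation}
Since $F_\beta$ is bounded on $[-\zeta_0,\infty)$, we have $0\le\Phi_\beta\le Cx_+^{\beta/3}$ in $D$. Thus $\Phi_\beta$ vanishes continuously on $\partial D$. It is positive in $D\cap\{x>0\}$ and zero in $D\cap\{x\le0\}$.

\textbf{Step 4: conclusion.} The polynomial $\Pi=v(12x+v^3)$ solves the equation and vanishes on $\partial D$. It is positive in $D\cap\{v>0\}$. In $D\cap\{v\le0\}$ we have $x>0$, $\zeta\in(-\zeta_0,0]$ and $\Pi=x^{4/3}\zeta(12+\zeta^3)$. By \eqref{eq:Fbeta} and since $\beta<4$, there is $C_2>0$ such that $|\Pi|\le C_2\Phi_\beta$ in $D\cap\{v\le0,\ x\le1\}$. Therefore
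\[
f_1=\Pi+4C_2\Phi_\beta,\qquad f_2=\Pi+2C_2\Phi_\beta
\]
are strictly positive in $D\cap Q_1$. Their quotient equals $1$ where $x\le0$, and it equals $2$ where $v=0$. The origin belongs to the closure of both $D\cap\{x\le0\}$ and $D\cap\{v=0\}$.
\end{proof}

Finally, we justify Remark~\ref{rem:main}(i). For $c\ge0$, the domain $\{v_n>c\,x_n^{1/3}\}$ is of class (V$_0$) by Step 1, so Theorem~\ref{thm:joint} applies for every $\Lambda$. For $c<0$, let $a=|c|^3/12$. Near the origin, the functions $f_i(ax_n,v_n)$ are positive absorbed solutions in this domain for $A=aI$ and $B=0$. Their quotient has no limit at the origin.

\end{document}
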